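\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Aut}{\operatorname{Aut}}

\title{The Anick automorphism is wild over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Anick automorphism of $F\langle x,y,z\rangle$ and both of its
nontrivial coordinates are wild over a field $F$ of any characteristic.
The proof is elementary and does not use the Shestakov--Umirbaev theory.
It also solves a problem of Drensky and Yu on wild coordinates. In addition,
we give a counterexample to the Jacobian criterion on which the earlier proofs
in characteristic $0$ rest, and we prove a replacement for it.
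\end{abstract}

\section{Introduction}

Let $F$ be a field and let $B=F\langle x,y,z\rangle$ be the free associative
algebra of rank three. We write $\varphi=(f_1,f_2,f_3)$ for the endomorphism
sending $x,y,z$ to its \emph{components} $f_1,f_2,f_3$, and we compose by the
rule $(\varphi\psi)(f)=\varphi(\psi(f))$. An \emph{elementary} automorphism
fixes two of the generators, multiplies the third by a nonzero scalar, and adds
to it a polynomial in the other two. Products of elementary automorphisms are
\emph{tame}; they form the group $TA(B)$. All other automorphisms are
\emph{wild}. A \emph{wild coordinate} is a component of some automorphism which
is not a component of any tame one.

In rank two there are no wild automorphisms \cite{Czer,Makar}. For the
polynomial algebra $F[x,y,z]$, Shestakov and Umirbaev \cite{SU} showed that the
Nagata automorphism is wild in characteristic $0$, and Kuroda \cite{Kuroda} has
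recently done so in characteristic $p\geq 7$. The standard test case for $B$ is
the Anick automorphism \cite[p.~343]{Cohn}
\[
\delta=(x+z(xz-zy),\ y+(xz-zy)z,\ z).
\]
It induces a tame automorphism of $F[x,y,z]$, and it becomes tame when a fourth
generator is added \cite{Smith}.

Drensky and Yu \cite{DY1} related $\delta$ to Cohn's nonelementary matrix
\cite{Cohn0} and deduced that $\delta$ is not a product of elementary
automorphisms fixing $z$. The main theorem of Umirbaev's paper \cite{U} states
that $\delta$ is wild in characteristic $0$. Starting from that paper, Drensky
and Yu \cite{DY2} derived, again in characteristic $0$, the wildness of the
coordinates $\delta(x),\delta(y)$ and of the automorphisms
\[
\omega_m=(x+z(xz-zy)^m,\ y+(xz-zy)^mz,\ z),\qquad m\geq 1 .
\]
They asked whether $\omega_m(x)$ and $\omega_m(y)$ are wild coordinates for
$m>1$ (see also \cite[Problem 2.34]{DY3}). The restriction on the
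characteristic comes from the presentation of the tame group of $F[x,y,z]$
found in \cite{Urel}, which depends on \cite{SU}. To our knowledge, no
automorphism of $B$ has been shown to be wild in positive characteristic.

We prove that, \emph{over every field and for every $m\geq1$, the elements
$\omega_m(x)$ and $\omega_m(y)$ are wild coordinates. In particular, the Anick
automorphism $\delta=\omega_1$ is wild over every field.} More is true. In the
free metabelian algebra of rank three, $\delta$ stays outside the group
generated by all automorphisms that move only one generator and all
automorphisms that commute with the reversal of words. This group is strictly
larger than the tame group, since some automorphisms of the first kind are wild
\cite{DY2,U26}.

The characteristic $0$ case also needs a new proof. The argument of \cite{U}
passes through the assertion \cite[Theorem 2.1]{U} that, for a tame
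automorphism inducing the identity on $F[x,y,z]$, a certain $2\times2$ block of
the Jacobian matrix is a product of elementary matrices. The same assertion is
used in \cite{DY2}. Proposition \ref{p:counter} shows that it is false. We keep
Umirbaev's idea of examining this block, but we place it in a larger group $G$
and show that Cohn's matrix is not in $G$. The group $G$ comes from the fact
that a divided difference $(p(s)-p(t))/(s-t)$ is symmetric in $s$ and $t$. Our
proofs use no result of \cite{DY2,Kuroda,SU,Urel,U}.

In Section 2 we define $G$, state two technical theorems, and derive from them
the wildness results and the counterexample. Section 3 describes $G$ by a
normal form and proves Theorem \ref{t:matrix}. Section 4 gives a factorization
of Jacobian matrices and proves Theorem \ref{t:main}.

\section{Main results}

Throughout, $F$ is an arbitrary field. We also write $y_1,y_2,y_3$ for $x,y,z$.
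The identity matrix is denoted by $E$, and transposition by $\top$.

Let $I$ be the commutator ideal of $B$. Then $C=B/I^2$ is the free metabelian
associative algebra of rank three. We use the same letters for elements and
automorphisms of $B$ and for those they induce in $C$. Let $*$ be the
anti-automorphism of $C$ fixing $x,y,z$. An automorphism of $C$ is a
\emph{Chein automorphism} if it fixes two of the generators, and it is
\emph{symmetric} if it commutes with $*$. Let $W$ be the subgroup of $\Aut C$
generated by the Chein automorphisms and the symmetric automorphisms.
Clearly $W$ contains every tame automorphism of $C$.

We call a component of an automorphism of $B$ \emph{strongly wild} if its image
in $C$ is not a component of any element of $W$. Such an element is a wild
coordinate of $B$. Every automorphism having it as a component is wild and
induces an automorphism of $C$ outside $W$.

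Put
\[
R=F[s,t],\qquad S=F[s+t,\,st].
\]
Thus $S$ is the ring of symmetric polynomials, and $R=S\oplus tS$. For a
homomorphism $\gamma:B\to F[z]$ and $f\in B$, let $\gamma_s(f),\gamma_t(f)\in R$
be the results of substituting $s$ and $t$ for $z$ in $\gamma(f)$. Define linear
maps $\partial_i^\gamma:B\to R$ by
\begin{equation}\label{e:leibniz}
\partial_i^\gamma(y_j)=\delta_{ij},\qquad
\partial_i^\gamma(fg)=\partial_i^\gamma(f)\,\gamma_t(g)
+\gamma_s(f)\,\partial_i^\gamma(g).
\end{equation}
These are specializations of the Fox derivatives of \cite{DL}. Since
$\gamma(I)=0$, we have $\partial_i^\gamma(I^2)=0$. So $\gamma$ and
$\partial_i^\gamma$ are defined on $C$.

For an endomorphism $\varphi$ of $C$ let
\[
J^\gamma(\varphi)=\bigl(\partial_i^\gamma(\varphi(y_j))\bigr)_{1\leq i,j\leq3},
\]
and let $J_2^\gamma(\varphi)$ be its upper left $2\times2$ block. We have
$\partial_i^\gamma(\varphi(f))
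=\sum_k\partial_i^\gamma(\varphi(y_k))\,\partial_k^{\gamma\varphi}(f)$,
because both sides obey the same product rule in $f$ and agree on the
generators. Hence
\begin{equation}\label{e:chain}
J^\gamma(\varphi\psi)=J^\gamma(\varphi)\,J^{\gamma\varphi}(\psi).
\end{equation}
In particular, $J^\gamma(\varphi)\in GL_3(R)$ for $\varphi\in\Aut C$. We denote
by $\nu$ the homomorphism with $\nu(x)=\nu(y)=0$ and $\nu(z)=z$.

Let $G$ be the subgroup of $GL_2(R)$ generated by $GL_2(S)$ and the matrices
\[
E+tN,\qquad N\in M_2(S),\quad N^2=0 .
\]
For such an $N$ and $h=h_0+th_1$ with $h_0,h_1\in S$, we have
\begin{equation}\label{e:split}
E+hN=(E+th_1N)(E+h_0N).
\end{equation}
Therefore $G$ contains the group $GE_2(R)$ generated by the elementary matrices
and the invertible diagonal matrices.

The first theorem is our necessary condition for tameness.

\begin{theorem}\label{t:main}
Let $f$ be a component of an automorphism $\varphi\in W$. Let $\gamma:C\to F[z]$
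be a homomorphism with $\gamma(z)=z$ and $\gamma(f)\in F$. Then every matrix of
$GL_2(R)$ having $(\partial_1^\gamma f,\partial_2^\gamma f)^\top$ as a column
belongs to $G$. In particular, if $\varphi\in W$ and $\nu\varphi=\nu$, then
$J_2^\nu(\varphi)\in G$.
\end{theorem}

The second theorem supplies matrices outside $G$. For a column
$u=(u_1,u_2)^\top$ let $u^\perp$ be the row $(-u_2,u_1)$. Note that
$u^\perp u=0$.

\begin{theorem}\label{t:matrix}
Let $u=(u_1,u_2)^\top$, where $u_1,u_2\in R$ have no nonconstant common factor,
and let $0\neq h\in R$. If $E+huu^\perp\in G$, then the ideal $(u_1,u_2)$ of $R$
is generated by two symmetric polynomials.
\end{theorem}

The proofs are given in Sections 4 and 3, respectively. We turn to the
consequences.

\begin{corollary}\label{c:anick}
Over every field, the Anick automorphism $\delta$ is wild, and its coordinates
$x+z(xz-zy)$ and $y+(xz-zy)z$ are strongly wild.
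\end{corollary}

\begin{proof}
Both coordinates are annihilated by $\nu$, and
\[
J_2^\nu(\delta)=\begin{pmatrix}1+st&t^2\\-s^2&1-st\end{pmatrix}
=E+uu^\perp,\qquad u=(t,-s)^\top .
\]
Every symmetric polynomial in the ideal $(s,t)$ lies in the ideal $(s+t,st)$,
which does not contain $t$. So $(s,t)$ is not generated by symmetric
polynomials, and $J_2^\nu(\delta)\notin G$ by Theorem \ref{t:matrix}. Now apply
Theorem \ref{t:main} to each column.
\end{proof}

Make $B$ an $R$-module by $s\cdot f=zf$ and $t\cdot f=fz$. The Anick
automorphism is the case $p=s$, $q=t$, $h=1$ of the next statement.

\begin{corollary}\label{c:linear}
Let $p,q\in R$ have no nonconstant common factor, and suppose that the ideal
$(p,q)$ is not generated by symmetric polynomials. Put $w=q\cdot x-p\cdot y$.
Then for every $0\neq h\in R$,
\[
\theta=(x+hp\cdot w,\ y+hq\cdot w,\ z)
\]
is an automorphism of $B$ whose first two components are strongly wild.
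\end{corollary}

\begin{proof}
Since $\theta$ fixes $z$ and $w$, replacing $h$ by $-h$ gives its inverse. We
have $\nu\theta=\nu$ and $J_2^\nu(\theta)=E+huu^\perp$ with $u=(q,-p)^\top$.
Theorems \ref{t:matrix} and \ref{t:main} apply as before.
\end{proof}

Next we consider a nonlinear family studied in \cite{DY2}. For
$H\in F\langle\xi,z\rangle$ and $w=xz-zy$ put
\[
\theta_H=(x+zH(w,z),\ y+H(w,z)z,\ z).
\]
This map fixes $z$ and $w$. Hence $\theta_H\theta_{H'}=\theta_{H+H'}$, and
$\theta_H$ is an automorphism. Let $I_0$ be the commutator ideal of
$F\langle\xi,z\rangle$. The freedom to choose $\gamma$ in the next proof plays
the role of the translation $x\mapsto x+1$ used in \cite{DY2}.

\begin{corollary}\label{c:nonlinear}
If $H\in F[z]+I_0^2$, then $\theta_H$ induces a tame automorphism of $C$. For
every other $H$, both $\theta_H(x)$ and $\theta_H(y)$ are strongly wild. In
particular, $\omega_m(x)$ and $\omega_m(y)$ are wild coordinates for all
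$m\geq1$, over every field.
\end{corollary}

\begin{proof}
If $H\in r(z)+I_0^2$, then $\theta_H$ induces $(x+zr(z),y+zr(z),z)$, which is
tame. Assume that $H\notin F[z]+I_0^2$.

Let $H_\xi,H_z\in F[\xi_1,s,\xi_2,t]$ be the derivatives of $H$ defined as in
(\ref{e:leibniz}), with left factors evaluated at $(\xi,z)=(\xi_1,s)$ and right
factors at $(\xi,z)=(\xi_2,t)$. A telescoping sum on monomials gives
\[
H(\xi_1,s)-H(\xi_2,t)=(\xi_1-\xi_2)H_\xi+(s-t)H_z .
\]
Suppose that $H_\xi=0$. Setting $s=t$, we see that the commutative image of $H$
does not depend on $\xi$, that is, $H\in F[z]+I_0$. Modulo $F[z]+I_0^2$, the
element $H$ is then a linear combination of the elements
$\xi^iz^j[\xi,z]\xi^kz^l$. Their derivatives with respect to $\xi$ are the
linearly independent polynomials $(t-s)\xi_1^is^j\xi_2^kt^l$, and this
derivative vanishes on $F[z]+I_0^2$. So $H\in F[z]+I_0^2$, a contradiction.

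Thus $H_\xi\neq0$. For $n>\deg H_\xi$ the substitution $\xi_1=s^n$, $\xi_2=t^n$
keeps the monomials of $H_\xi$ distinct. Fix such an $n$. Then
\[
h=H_\xi(s^n,s,t^n,t)\neq0 .
\]
Let $\gamma$ be any homomorphism with $\gamma(z)=z$ and
$\gamma(x)-\gamma(y)=z^{n-1}$. Then $\gamma(w)=z^n$, and (\ref{e:leibniz}) gives
$\partial_i^\gamma(H(w,z))=h\,\partial_i^\gamma(w)$ for $i=1,2$. Consequently,
\[
J_2^\gamma(\theta_H)=E+huu^\perp,\qquad u=(t,-s)^\top .
\]
This matrix is not in $G$, by Theorem \ref{t:matrix}. Choosing
$\gamma(x)=-zH(z^n,z)$ gives $\gamma(\theta_H(x))=0$. Choosing instead
$\gamma(y)=-zH(z^n,z)$ gives $\gamma(\theta_H(y))=0$. By Theorem \ref{t:main},
both components are strongly wild. Finally, $\omega_m=\theta_H$ for $H=\xi^m$.
\end{proof}

Taking $H=\xi^m-\xi^k$ with $m\neq k$, we see that the automorphisms $\omega_m$
lie in distinct cosets of $TA(B)$. So $TA(B)$ has infinite index in $\Aut B$
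over every field, finite fields included.

\smallskip

We end this section by showing that $G$ cannot be replaced by $GE_2(R)$ in
Theorem \ref{t:main}.

\begin{proposition}\label{p:counter}
Let $\psi=(x+z^2,y+z^3,z)$ and $\sigma=(x,y,z+[x,y])$. Then
$\varphi=\psi\sigma\psi^{-1}$ is a tame automorphism of $B$ inducing the
identity on $F[x,y,z]$, but $J_2^\nu(\varphi)\notin GE_2(R)$.
\end{proposition}

\begin{proof}
Only the last assertion needs proof. With $v=[x+z^2,y+z^3]$ we have
\[
\varphi=\bigl(x+z^2-(z+v)^2,\ \ y+z^3-(z+v)^3,\ \ z+v\bigr).
\]
Put $a=s+t$, $b=s^2+st+t^2$, $c=s-t$. Then $\nu(v)=0$ and
\[
\partial_1^\nu v=t^3-s^3=-bc,\qquad \partial_2^\nu v=s^2-t^2=ac .
\]
For $i=1,2$ we have $\partial_i^\nu((z+v)^2)=a\,\partial_i^\nu v$ and
$\partial_i^\nu((z+v)^3)=b\,\partial_i^\nu v$. Therefore
\[
J_2^\nu(\varphi)=\begin{pmatrix}1+abc&b^2c\\-a^2c&1-abc\end{pmatrix}
=E+cuu^\perp,\qquad u=(b,-a)^\top .
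\]
The automorphism $\rho:s\mapsto s+1,\ t\mapsto t$ of $R$ sends the ideal
$(a,b)=(s+t,t^2)$ to $(s+t+1,t^2)$. The latter vanishes at $(-1,0)$ and not at
$(0,-1)$, so it is not generated by symmetric polynomials. By Theorem
\ref{t:matrix}, $\rho(J_2^\nu(\varphi))$ is not in $G$, hence not in $GE_2(R)$.
It remains to note that $\rho$ preserves $GE_2(R)$.
\end{proof}

The last step can also be checked by Cohn's leading form test (see \cite{Cohn0}
and \cite[Section 2]{DY2}): the leading forms $abc$ and $-a^2c$ of the first
column do not divide one another.

Our $J_2^\nu(\varphi)$ is the matrix $\nu(J_2(\varphi))$ of \cite{U}, with
$s=z'\otimes1$ and $t=1\otimes z$. So Proposition \ref{p:counter} contradicts
Theorem 2.1 and Lemma 4.4 of that paper. The gap is in the induction proving its
Lemma 4.3. There a determinant is written as $\lambda_1\mu$ and is taken to be
divisible by $\mu$, whereas $\lambda_1$ is only known to lie in the localization
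at $\mu$.

We do not recover all the consequences drawn from that theorem. For an
automorphism $\varphi=(f,g,z)$ with $f,g$ linear in $x,y$, Corollary 2.2 of
\cite{U} asserts that tameness is equivalent to $J_2^\nu(\varphi)\in GE_2(R)$.
Theorem \ref{t:main} gives wildness when $J_2^\nu(\varphi)\notin G$, and leaves
the case $J_2^\nu(\varphi)\in G\setminus GE_2(R)$ undecided.

\section{A characterization of the group $G$}

Put $a=s+t$ and $K=F(a)$. Inverting the nonzero elements of $F[a]$ in
$R=F[a,t]$ and in $S=F[a,st]$, we obtain the principal ideal domains
\[
R_K=K[t],\qquad S_K=K[st].
\]
We have $R_K=S_K\oplus tS_K$, and hence $R\cap S_K=S$. In this section $\deg$ is
the degree in $t$ over $K$, with $\deg0=-\infty$. Since $st=at-t^2$, the nonzero
elements of $S_K$ have even degree. Therefore
\begin{equation}\label{e:parity}
\deg(c+tb)\geq1+\deg b\qquad\text{for all } b,c\in S_K .
\end{equation}

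For columns $u,v$ we write $\langle u,v\rangle=u^\perp v=\det(u,v)$. Let
$\mathcal N$ be the set of nonzero $N\in M_2(S_K)$ with $N^2=0$. The kernel and
the image of $N\in\mathcal N$ in $F(s,t)^2$ are the same line $\ell(N)$. This
line is spanned by a unimodular column $u\in S_K^2$, and $N=huu^\perp$ for a
nonzero scalar $h$. The entries of $uu^\perp$ generate the unit ideal of $S_K$,
so $h\in S_K$.

A product
\[
(E+tN_1)(E+tN_2)\cdots(E+tN_k),\qquad k\geq0,\quad N_i\in\mathcal N,
\]
is called \emph{reduced} if $\ell(N_i)\neq\ell(N_{i+1})$ for $1\leq i<k$. The
normal form below is a variant of Nagao's amalgam decomposition of $GL_2(K[t])$
\cite{Nagao}. We prove it directly, by a degree argument in the spirit of
\cite{Cohn0}.

\begin{lemma}\label{l:reduced}
A reduced product with $k\geq1$ factors does not belong to $M_2(S_K)$.
\end{lemma}

\begin{proof}
Number the factors from the right, and suppose that
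$(E+tN_k)\cdots(E+tN_1)\in M_2(S_K)$. Write $N_i=h_iu_iu_i^\perp$ with columns
$u_i\in S_K^2$ and $0\neq h_i\in S_K$. Choose $u_0\in S_K^2$ with
$\langle u_0,u_1\rangle\neq0$, and put
\[
v_0=u_0,\qquad v_i=(E+tN_i)v_{i-1}\quad(1\leq i\leq k),\qquad u_{k+1}=v_k .
\]
By our assumption, $u_{k+1}\in S_K^2$. Let $\lambda_0=0$ and
$\lambda_i=\langle u_i,v_{i-1}\rangle$ for $1\leq i\leq k+1$. Then
\[
v_i=v_{i-1}+th_i\lambda_iu_i\quad(1\leq i\leq k),\qquad
\lambda_i=\langle u_i,v_i\rangle\quad(0\leq i\leq k).
\]
The elements $b_i=\langle u_i,u_{i+1}\rangle$ $(0\leq i\leq k)$ and
$c_i=\langle u_{i+1},u_{i-1}\rangle$ $(1\leq i\leq k)$ lie in $S_K$. Cramer's
rule gives
\[
b_{i-1}u_{i+1}+b_iu_{i-1}+c_iu_i=0 .
\]
Pair this identity with $v_{i-1}$ and use
$\lambda_{i+1}=\langle u_{i+1},v_{i-1}\rangle-th_ib_i\lambda_i$. We obtain
\begin{equation}\label{e:rec}
b_{i-1}\lambda_{i+1}=-b_i\lambda_{i-1}-(c_i+th_ib_{i-1}b_i)\lambda_i,
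\qquad 1\leq i\leq k .
\end{equation}

We claim that $\deg\lambda_i>\deg\lambda_{i-1}$, and in particular
$\lambda_i\neq0$, for $1\leq i\leq k+1$. This holds for $i=1$ because
$\lambda_1=-b_0\neq0$. Suppose that it holds for some $i\leq k$. The elements
$b_0,\dots,b_{k-1}$ are nonzero, by the choice of $u_0$ and because the product
is reduced. If $i=k$, then also $b_k=\lambda_k\neq0$. So $b_{i-1}b_i\neq0$. By
(\ref{e:parity}), the last term of (\ref{e:rec}) has degree at least
\[
1+\deg b_{i-1}+\deg b_i+\deg\lambda_i>\deg(b_i\lambda_{i-1}).
\]
Hence $\deg\lambda_{i+1}\geq1+\deg b_i+\deg\lambda_i$, and the claim follows.
But $\lambda_{k+1}=\langle v_k,v_k\rangle=0$, a contradiction.
\end{proof}

\begin{theorem}\label{t:normal}
Every $M\in GL_2(R_K)$ has a unique expression
\begin{equation}\label{e:normal}
M=(E+tN_1)\cdots(E+tN_k)\,P,
\end{equation}
where the product of the first $k\geq0$ factors is reduced and
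$P\in GL_2(S_K)$. Moreover, $M\in G$ if and only if
$N_1,\dots,N_k\in M_2(S)$ and $P\in GL_2(S)$.
\end{theorem}

\begin{proof}
The ring $R_K$ is Euclidean, so $GL_2(R_K)$ is generated by elementary matrices
and diagonal matrices over $K$. By (\ref{e:split}), which also holds over $S_K$,
it is generated by $GL_2(S_K)$ and the matrices $E+tN$, $N\in\mathcal N$. This
generating set is closed under inversion. Any word in it can be brought to the
form (\ref{e:normal}) by deleting factors equal to $E$ and applying the rules
\begin{align*}
P(E+tN)&=(E+tPNP^{-1})P,\\
(E+tN)(E+tN')&=E+t(N+N')\qquad\text{if }\ell(N)=\ell(N').
\end{align*}
This proves existence. If $M\in G$, we may start from a word in which every $N$
lies in $M_2(S)$ and every $P$ lies in $GL_2(S)$. The rules preserve this
property. So the last assertion will follow from uniqueness.

Suppose that $QP=Q'P'$, where $Q,Q'$ are reduced products with different
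sequences of factors. Cancel their longest common initial segment. Write
$Q'^{-1}Q$ as a product, using $(E+tN)^{-1}=E-tN$. If the two factors $E-tN'$
and $E+tN$ meeting at the junction have the same line, merge them into
$E+t(N-N')$; here $N\neq N'$, so this factor again has that line. The result is
a nonempty reduced product equal to $P'P^{-1}$, contrary to Lemma
\ref{l:reduced}. Thus the sequences of factors coincide, and then $P=P'$.
\end{proof}

For example, the normal form of Cohn's matrix is
\[
\begin{pmatrix}1+st&t^2\\-s^2&1-st\end{pmatrix}=(E+tN)(E-tPNP^{-1})P,
\]
where
\[
N=\frac1a\begin{pmatrix}1&-1\\1&-1\end{pmatrix},\qquad
P=\begin{pmatrix}1&0\\-a^2&1\end{pmatrix}.
\]
The denominator $a$ shows that this matrix is not in $G$. The general case
follows the same pattern.

\begin{proof}[Proof of Theorem \ref{t:matrix}]
The entries of $u$ remain coprime in the principal ideal domain $R_K$. So $u$ is
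the first column of a matrix of $GL_2(R_K)$. By Theorem \ref{t:normal},
\[
u=Qv,\qquad Q=(E+tN_1)\cdots(E+tN_k)\ \text{ reduced},\qquad 0\neq v\in S_K^2 .
\]
Take such an expression with $k$ minimal. We show that $Q\in G$. This is clear
for $k=0$, so let $k\geq1$. By minimality, $v\notin\ell(N_k)$.

Write $h=h_0+th_1$ with $h_0,h_1\in S$, and put $N=vv^\perp$ and $P=E+h_0N$.
Since $\det Q=1$, we have $u^\perp=v^\perp Q^{-1}$. Hence
\begin{equation}\label{e:conj}
E+huu^\perp=Q(E+hN)Q^{-1}=Q\,(E+th_1N)\,(PQ^{-1}P^{-1})\,P .
\end{equation}
Here
\[
PQ^{-1}P^{-1}=(E-tPN_kP^{-1})\cdots(E-tPN_1P^{-1})
\]
is a reduced product, and the line of its first factor is $P\ell(N_k)$.

If $h_1\neq0$, then (\ref{e:conj}) is a normal form, because
$\ell(N_k)\neq\ell(N)$ and $P\ell(N_k)\neq P\ell(N)=\ell(N)$. If $h_1=0$, then
$h_0\neq0$, and $\ell(N)$ is the only line preserved by $P$. So
$P\ell(N_k)\neq\ell(N_k)$, and (\ref{e:conj}) is a normal form once the trivial
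factor is omitted. In both cases $N_1,\dots,N_k$ occur in the normal form of an
element of $G$. By Theorem \ref{t:normal}, they lie in $M_2(S)$. Thus $Q\in G$.

It follows that the entries of $v=Q^{-1}u$ lie in $R\cap S_K=S$. Since
$Q\in GL_2(R)$, they generate the same ideal of $R$ as the entries of $u$.
\end{proof}

\section{A factorization of Jacobian matrices}

For a homomorphism $\gamma:C\to F[z]$ and $f\in C$ put
\[
D^\gamma(f)=\frac{\gamma_s(f)-\gamma_t(f)}{s-t},\qquad
d(\gamma)=\bigl(D^\gamma(x),D^\gamma(y),D^\gamma(z)\bigr).
\]
The polynomial $D^\gamma(f)$ does not change when $s$ and $t$ are interchanged.
So \emph{the row $d(\gamma)$ has entries in $S$ for every $\gamma$}. We denote by
$e_1,e_2,e_3$ the rows of the $3\times3$ identity matrix.

\begin{lemma}\label{l:row}
For every endomorphism $\varphi$ of $C$ we have
$d(\gamma\varphi)=d(\gamma)J^\gamma(\varphi)$.
\end{lemma}

\begin{proof}
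The linear maps $D^\gamma$ and $\sum_iD^\gamma(y_i)\partial_i^\gamma$ both
satisfy the product rule in (\ref{e:leibniz}) and agree on the generators. So
they are equal. Evaluate them at $\varphi(y_j)$.
\end{proof}

\begin{lemma}\label{l:step}
Let $\sigma$ be a Chein automorphism or a symmetric automorphism of $C$, and let
$\gamma:C\to F[z]$ be any homomorphism. Then
\[
J^\gamma(\sigma)=(E+tN)P,
\]
where $P\in GL_3(S)$, $N\in M_3(S)$, $N^2=0$, and $d(\gamma)N=0$.
\end{lemma}

\begin{proof}
Put $J=J^\gamma(\sigma)$ and $\alpha=\det J$. Since $J\in GL_3(R)$, we have
$0\neq\alpha\in F$.

Let $\sigma$ be symmetric. For a monomial $f$, the derivative
$\partial_i^\gamma(f)$ is the sum of $\gamma_s(f')\gamma_t(f'')$ over all
factorizations $f=f'y_if''$. Hence, for every $f\in C$, the polynomial
$\partial_i^\gamma(f^*)$ is obtained from $\partial_i^\gamma(f)$ by
interchanging $s$ and $t$. The components of $\sigma$ are fixed by $*$, so
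$J\in GL_3(S)$. Take $N=0$ and $P=J$.

Now let $\sigma$ fix the two generators other than $y_j$. Then $J$ differs from
$E$ only in column $j$, and its $(j,j)$ entry is $\alpha$. Using $R=S\oplus tS$,
write
\[
J=P+t\,ve_j,
\]
where $P\in M_3(S)$ and $v\in S^3$ is a column. Then $e_jv=0$,
$e_jP=\alpha e_j$, and $\det P=\alpha$. So $N=\alpha^{-1}ve_j$ satisfies $N^2=0$
and $J=(E+tN)P$. By Lemma \ref{l:row},
\[
d(\gamma\sigma)=d(\gamma)P+t\,(d(\gamma)v)\,e_j .
\]
The entries of $d(\gamma\sigma)$ and $d(\gamma)P$ lie in $S$, and so does
$d(\gamma)v$. Since $S\cap tS=0$, we get $d(\gamma)v=0$. Hence $d(\gamma)N=0$.
\end{proof}

Let $\widehat G$ be the group of all matrices of $GL_3(R)$ of the block form
\[
T=\begin{pmatrix}M&*\\0&1\end{pmatrix},\qquad M\in G .
\]

\begin{lemma}\label{l:factor}
Let $\gamma:C\to F[z]$ be a homomorphism with $\gamma(z)=z$, and let $L$ be the
matrix with rows $e_1,e_2,d(\gamma)$. For every $\varphi\in W$ there are
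$T\in\widehat G$ and $P\in GL_3(S)$ such that
\[
L\,J^\gamma(\varphi)=TP,\qquad e_3P=d(\gamma\varphi).
\]
\end{lemma}

\begin{proof}
The second equality follows from the first and Lemma \ref{l:row}, because
$e_3T=e_3$ and $e_3L=d(\gamma)$. Both families of generators of $W$ are closed
under inversion. So we may argue by induction on the length of $\varphi$ as a
product of generators. Since $D^\gamma(z)=1$, we have $L\in GL_3(S)$, and for the
identity automorphism we take $T=E$, $P=L$.

Suppose that $LJ^\gamma(\varphi)=TP$, and let $\sigma$ be a generator. Lemma
\ref{l:step}, applied to the homomorphism $\gamma\varphi$, gives
$J^{\gamma\varphi}(\sigma)=(E+tN)P_1$ with $d(\gamma\varphi)N=0$. By
(\ref{e:chain}),
\[
L\,J^\gamma(\varphi\sigma)=T\,(E+tN')\,PP_1,\qquad N'=PNP^{-1}\in M_3(S).
\]
We have $N'^2=0$ and $e_3N'=d(\gamma\varphi)NP^{-1}=0$. Therefore
\[
N'=\begin{pmatrix}N''&*\\0&0\end{pmatrix},\qquad N''\in M_2(S),\quad N''^2=0 .
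\]
Thus $E+tN'\in\widehat G$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $f=\varphi(y_j)$. Write $LJ^\gamma(\varphi)=TP$ as in Lemma \ref{l:factor},
and let $M\in G$ be the upper left block of $T$. The $(3,j)$ entry of $P$ is
$D^\gamma(f)$, which is zero because $\gamma(f)\in F$. So column $j$ of $P$ has
the form $(p_1,p_2,0)^\top$. As $P$ is invertible over $S$, we have
$p_1S+p_2S=S$. Hence $(p_1,p_2)^\top$ is the first column of some
$P'\in SL_2(S)$.

The matrices $LJ^\gamma(\varphi)$ and $J^\gamma(\varphi)$ have the same first two
rows. Therefore
\[
(\partial_1^\gamma f,\partial_2^\gamma f)^\top=M(p_1,p_2)^\top
\]
is the first column of $MP'\in G$. Let $X\in GL_2(R)$ have this vector as a
column. Since $G$ contains the permutation matrices, we may assume that it is the
first column. Then $(MP')^{-1}X$ is an invertible upper triangular matrix, so it
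lies in $GE_2(R)\subseteq G$. Hence $X\in G$.

Finally, suppose that $\nu\varphi=\nu$. Since $d(\nu)=e_3$, Lemma \ref{l:row}
shows that the last row of $J^\nu(\varphi)$ is $e_3$. So
$J_2^\nu(\varphi)\in GL_2(R)$, and the first part applies with $\gamma=\nu$ and
$f=\varphi(x)$.
\end{proof}

\end{document}
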